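\documentclass[10pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}\baselineskip=17pt

\title{Piecewise expanding maps and o-minimal structures}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $T$ be a piecewise $C^2$ expanding map of $[0,1]^d$ that is definable in an o-minimal structure over $\R$.
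We determine the dimensions in which $T$ must preserve an absolutely continuous probability measure.
For $d=2$ it always does, there are finitely many ergodic such measures, and their basins cover almost every point.
This extends the theorem of Buzzi and Tsujii on piecewise analytic maps.
For every $d\geq 3$ and every finite $r$ we construct a semialgebraic piecewise $C^r$ expanding map, with rational branches,
that has no absolutely continuous invariant probability measure and no physical measure.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $X=[0,1]^d$, and let $m$ be Lebesgue measure on $X$. Let $T$ be a map of $X$ into itself that is smooth and expanding
on each of finitely many pieces. The first question about the statistics of its orbits is whether $T$ preserves a probability
measure that is absolutely continuous with respect to $m$. We call such a measure an \emph{acip}. We work with the following
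class of maps.

\begin{definition}\label{defpe}
Let $r\geq 2$. A piecewise $C^r$ expanding map of $X$ is given by a number $\lambda>1$, finitely many disjoint open sets
$U_a\subseteq(0,1)^d$, and maps $f_a$, subject to the following conditions.
\begin{enumerate}
\item The closures $\cl(U_a)$ cover $X$, and the singular set $S=X\setminus\bigcup_aU_a$ has measure zero.
\item The branch $f_a$ is a $C^r$ diffeomorphism from a neighborhood of $\cl(U_a)$ onto an open subset of $\R^d$, and $f_a(U_a)\subseteq X$.
\item We have $|Df_a(x)v|\geq\lambda|v|$ for all $x\in\cl(U_a)$ and $v\in\R^d$.
\end{enumerate}
We put $T=f_a$ on $U_a$, and we leave $T$ undefined on $S$.
\end{definition}

For $d=1$ an acip always exists, by the theorem of Lasota and Yorke \cite{LY}. In higher dimensions the discontinuities of the
iterates of $T$ can accumulate near a point, and cut a small set faster than it is expanded. Most existence results exclude this by
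assuming that the expansion dominates some measure of the complexity of the partition; see \cite{Keller}, \cite{GB},
\cite{Saussol} and \cite{Liverani}. Cowieson \cite{Cowieson} proved that an acip exists for generic maps.
Some hypothesis is necessary. For every finite $r$, Tsujii \cite{TsujiiCr} constructed a piecewise $C^r$ expanding map of the plane
under which the images of an open set shrink, and Buzzi \cite{BuzziCr} obtained from it maps with no acip and maps with
infinitely many ergodic ones.

Two classes of maps are known to need neither a complexity assumption nor genericity. One consists of the piecewise affine maps with polyhedral
pieces, which Tsujii \cite{TsujiiLin} treated in every dimension. The other is covered by the following theorem, found
independently in \cite{BuzziAn} and \cite{TsujiiAn}.

\begin{theorem}[Buzzi, Tsujii]\label{thmBT}
Let $T$ be a piecewise expanding map of $[0,1]^2$. Suppose that the boundary of each piece consists of finitely many compact
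analytic arcs, and that each branch is analytic on a neighborhood of the closure of its piece. Then $T$ has an acip.
\end{theorem}

The counterexamples use boundaries that oscillate infinitely often near a point, which analytic arcs and polyhedra cannot do.
This raises the question whether the absence of oscillation is enough by itself, in the plane and beyond. The standard way to
forbid oscillation, for a map and for all of its iterates, is to require definability in an o-minimal structure.
To our knowledge the question was open in every dimension $d\geq2$, already for semialgebraic maps. We answer it in all dimensions.

\begin{definition}\label{defomin}
A structure over the real field consists of a boolean algebra of subsets of $\R^n$ for each $n\geq1$, whose members are called
definable. It is required that algebraic sets are definable, and that cartesian products and coordinate projections of definable
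sets are definable. The structure is o-minimal if every definable subset of $\R$ has finitely many connected components.
\end{definition}

The smallest example is formed by the semialgebraic sets. Larger ones contain the graphs of all analytic functions restricted to
compact boxes together with the graph of the exponential function \cite{vdDM}, or the graphs of all Pfaffian functions
\cite{Speissegger}. We fix an o-minimal structure once and for all. A map is called definable if its graph is.
A piecewise expanding map is called definable if the sets $U_a$ and the restrictions $f_a|_{U_a}$ are definable.

Let $X_\infty$ be the set of points whose orbit never meets $S$. It has full measure. The empirical measures of $x\in X_\infty$
are the averages of the Dirac masses at $x,Tx,\ldots,T^{n-1}x$. The basin of a probability measure is the set of points whose
empirical measures converge weakly to it, and the measure is called physical if its basin has positive volume.
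A density is a nonnegative function of integral $1$. The transfer operator $\LL$ on $L^1(m)$ is defined by
$\int\psi\,\LL\varphi\,dm=\int(\psi\circ T)\,\varphi\,dm$ for bounded $\psi$.

\begin{theorem}\label{thmplane}
Let $T$ be a definable piecewise $C^2$ expanding map of $[0,1]^2$.
\begin{enumerate}
\item The map $T$ has at least one and at most finitely many ergodic acips. Every acip is a convex combination of them,
and the union of their basins has full measure.
\item There are densities $g_1,\ldots,g_H$ with disjoint supports, permuted by $\LL$, such that for every $\varphi\in L^1(m)$
there are numbers $c_1,\ldots,c_H$ with
\[
\Big\|\LL^n\Big(\varphi-\sum_{i=1}^Hc_ig_i\Big)\Big\|_{L^1}\longrightarrow0 .
\]
If $\varphi$ is Lipschitz, the convergence is exponentially fast.
\end{enumerate}
\end{theorem}

The maps of Theorem \ref{thmBT} are definable in the structure of \cite{vdDM}, so that theorem is a special case.
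Theorem \ref{thmplane} also applies to maps cut along curves such as $y=x^{\sqrt2}$ and $y=e^{-1/x}$, which may be tangent to
each other to infinite order. It allows branches that contain a term such as $x^5/(x^2+y^2)$ and are only twice differentiable.

The restriction to the plane cannot be removed, even in the smallest o-minimal structure.

\begin{theorem}\label{thmspace}
Let $d\geq3$ and $r\geq2$ be integers. There is a piecewise $C^r$ expanding map of $[0,1]^d$, with semialgebraic pieces and
branches given by rational functions, such that the empirical measures of almost every point fail to converge.
In particular, this map has no acip and no physical measure.
\end{theorem}

Together with \cite{LY}, the two theorems give the following answer.

\begin{corollary}
Fix an o-minimal structure and an integer $r\geq2$. Every definable piecewise $C^r$ expanding map of $[0,1]^d$ has an acip
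if and only if $d\leq2$.
\end{corollary}

Our three-dimensional example is very nearly piecewise analytic. There is a single point of $X$ such that, away from it,
every branch is analytic at each point of the closure of its piece. This point is essential to the construction.
We therefore make no claim about maps in dimension $d\geq3$ whose branches are analytic, or $C^\infty$, on the whole closure of each piece.\\

The paper is organized as follows. Section \ref{secomin} contains two lemmas on definable plane curves, which are the only
consequences of o-minimality that we need. In Section \ref{secorbits} we follow a small disc along an orbit, letting it grow at a rate
slower than $\lambda$ and shrinking it whenever it meets $S$. We prove that this happens at an arbitrarily small proportion of the times.

This is the main step in the plane, and the reason behind it is as follows. If the disc meets $S$ twice in quick succession, then its
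radius is comparable to the gap between $S$ and one of finitely many curves. By o-minimality this gap grows at least linearly with
the distance from the point where the two meet. That distance is multiplied by at least $\lambda$ at each step, so the gap soon outgrows
the disc, and the same curve is not seen again.

In Section \ref{secgrowth} we deduce a growth inequality, of the kind introduced by Chernov \cite{Chernov} for billiards.
In Section \ref{secproofplane} we turn it into a bound for $\LL$ and prove Theorem \ref{thmplane}. There we decompose densities into
indicator functions of dyadic squares. Atomic decompositions of this type were applied to transfer operators by Arbieto and Smania \cite{AS}.

In dimension three the gap between two surfaces depends on two variables, and it can shrink while both of them grow.
In Section \ref{secexample} we use this to build a map under which the images of an open set collapse, and in
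Section \ref{secproofspace} we prove Theorem \ref{thmspace}. The idea of shrinking an open set by superposing its slices, and of
sending the rest of the space into that set, comes from \cite{TsujiiCr} and \cite{BuzziCr}. The new point is to achieve this without oscillation.
The time averages diverge for the same reason as in Bowen's heteroclinic example, see \cite{Takens}.

\section{O-minimal structures}\label{secomin}

We use the following standard facts, all of which can be found in \cite[Chapters 1, 3, 4 and 7]{vdD}.
\begin{enumerate}[i)]
\item Closures of definable sets, their images and preimages under definable maps, and the distance to a definable set are definable.
\item Every definable set is a finite union of $C^1$ cells.
\item A definable function on $(0,1)$ is continuous and monotone on some interval $(0,r_0)$.
\item Definable injections preserve dimension, and definable sets of dimension zero are finite.
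If $A$ is definable and nonempty, then $\cl(A)\setminus A$ has smaller dimension than $A$.
\end{enumerate}
In this section $S\subseteq\R^2$ is a nonempty compact definable set of dimension at most $1$, and $\delta(y)=\dist(y,S)$.
We write $\Delta(y,\rho)$ for the open disc with center $y$ and radius $\rho$.

\begin{lemma}\label{lemtube}
There is a constant $C=C(S)$ such that for all $y\in\R^2$ and all $\rho,\varepsilon>0$ the set
$\{y'\in\Delta(y,\rho):\delta(y')<\varepsilon\rho\}$ has area at most $C\varepsilon\rho^2$.
\end{lemma}

\begin{proof}
We may assume $\varepsilon\leq1$. Decompose $S$ into $C^1$ cells, and subdivide each arc at finitely many points so that on each part
the slope has absolute value always $\leq1$ or always $\geq1$. Then $S$ is a finite union of points and of graphs of $1$-Lipschitz functions over
intervals of one of the two axes. So $S\cap\Delta(y,2\rho)$ is covered by $O(1/\varepsilon)$ discs of radius $\varepsilon\rho$.
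The discs with the same centers and twice the radius cover the set in question.
\end{proof}

The next lemma says that the gap between two definable curves opens at least linearly. It is the statement that has no analogue for surfaces.

\begin{lemma}\label{lemgap}
Let $W\subseteq\R^2\setminus S$ be a bounded definable set of dimension at most $1$. There are $\eta>0$, finitely many sets
$\Gamma_1,\ldots,\Gamma_I\subseteq W$, and points $p_1,\ldots,p_I\in S$ with the following properties.
\begin{enumerate}
\item Every $b\in W$ with $\delta(b)<\eta$ lies in some $\Gamma_i$.
\item If $b\in\Gamma_i$ and $\delta(b)\to0$, then $b\to p_i$.
\item If $b,b'\in\Gamma_i$ and $|b'-p_i|\geq|b-p_i|$, then
\[
\frac{\delta(b')}{|b'-p_i|}\geq\frac12\cdot\frac{\delta(b)}{|b-p_i|}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The set $P=S\cap\cl(W)$ is contained in $\cl(W)\setminus W$, so it is finite. For $p\in P$ consider the definable set
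$\{(\rho,b):b\in W,\ |b-p|=\rho\}$, which has dimension at most $1$. By cell decomposition there is $r_0>0$ such that its part over
$0<\rho<r_0$ is a finite union of graphs of definable maps $\rho\mapsto b_i(\rho)$.

Each function $\delta(b_i(\rho))/\rho$ is definable and takes values in $(0,1]$, and we may assume that it is monotone on $(0,r_0)$.
If it is nondecreasing, then (3) holds on the image of $b_i$. Otherwise it has a positive finite limit at $0$, and (3) holds after decreasing $r_0$.
We take $r_0$ so small that the discs $\Delta(p,2r_0)$, $p\in P$, are disjoint. We let the $\Gamma_i$ be the images of all the maps $b_i$,
for all $p\in P$, and we let $p_i$ be the corresponding point $p$.

By compactness, $\delta$ has a positive lower bound on the part of $\cl(W)$ outside any given neighborhood of $P$. This gives (1) and (2).
\end{proof}

\section{Orbits near the singular set}\label{secorbits}

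Until the end of Section \ref{secproofplane}, $T$ is a definable piecewise $C^2$ expanding map of $X=[0,1]^2$. Its singular set $S$ is
compact and definable, has dimension $1$, and contains $\partial X$. We keep the notation $\delta(y)=\dist(y,S)$.

We decrease $\lambda$ slightly, keeping $\lambda>1$. By compactness and the inverse function theorem there is then $\delta_0>0$ such that
for every $a$ and every $x\in\cl(U_a)$ the branch $f_a$ is defined on $\Delta(x,\delta_0)$, and
\begin{equation}\label{eqexp}
\begin{aligned}
|f_a(y)-f_a(y')|&\geq\lambda|y-y'| &&\text{for } y,y'\in\Delta(x,\delta_0),\\
f_a(\Delta(x,\rho))&\supseteq\Delta(f_a(x),\lambda\rho) &&\text{for } \rho\leq\delta_0 .
\end{aligned}
\end{equation}
We may also assume that the functions $\log|\det Df_a|$ are Lipschitz on these discs, with a common constant. We put
\[
\mu=\sqrt\lambda,\qquad \kappa=\mu/\lambda<1 .
\]
We write $x_t=T^tx$. For a word $w=(a_0,\ldots,a_{t-1})$ let $Z_w$ be the open set of those $x$ with $x_j\in U_{a_j}$ for $0\leq j<t$.
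On $Z_w$ the map $T^t$ is injective, and it agrees with $f_w=f_{a_{t-1}}\circ\cdots\circ f_{a_0}$, which is defined on a neighborhood of $\cl(Z_w)$.

Let $Q\subseteq X$ be a dyadic square of side $\ell=\ell(Q)$. For $x\in\inte(Q)$ we define, as long as the orbit is defined,
\[
\rho_0(x)=\dist(x,\partial Q),\qquad \rho_{t+1}(x)=\mu\min\{\rho_t(x),\delta(x_t)\}.
\]
Equivalently,
\begin{equation}\label{eqrho}
\rho_t(x)=\min\Big\{\mu^t\dist(x,\partial Q),\ \min_{0\leq j<t}\mu^{t-j}\delta(x_j)\Big\}.
\end{equation}
In particular $\rho_t\leq\mu^t\ell$. We shall only consider times $t\leq N$, where $N$ is chosen before $\ell$, and we always assume $\mu^N\ell\leq\delta_0$.

\begin{lemma}\label{lempull}
There is a constant $C_0$, depending only on $T$, with the following property. Let $w$ be a word of length $t\leq N$, let
$x\in Z_w\cap\inte(Q)$, and let $y'\in\Delta(x_t,\rho_t(x))$. Then $y'=y_t$ for some $y\in Z_w\cap\inte(Q)$, and
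\begin{gather}
|y_j-x_j|\leq\lambda^{-(t-j)}|y_t-x_t|\qquad(0\leq j\leq t),\label{eqpull}\\
|\rho_t(y)-\rho_t(x)|\leq|y_t-x_t|,\label{eqlip}\\
\big|\log|\det DT^t(y)|-\log|\det DT^t(x)|\big|\leq C_0|y_t-x_t|.\label{eqdist}
\end{gather}
\end{lemma}

\begin{proof}
We construct $y$ and prove (\ref{eqpull}) by induction on $t$, the case $t=0$ being clear. Let $y'\in\Delta(x_{t+1},\rho_{t+1}(x))$,
and let $x_t\in U_a$. Since $\mu<\lambda$, (\ref{eqexp}) gives a point $y''$ with $f_a(y'')=y'$ and
\[
|y''-x_t|\leq\lambda^{-1}|y'-x_{t+1}|<\min\{\rho_t(x),\delta(x_t)\}.
\]
The disc $\Delta(x_t,\delta(x_t))$ is connected and misses $S$, so it lies in $U_a$. Hence $Ty''=y'$, and we apply the induction hypothesis to $y''$.

By (\ref{eqpull}), each term in (\ref{eqrho}) changes by at most $|y_t-x_t|$ when $x$ is replaced by $y$. This gives (\ref{eqlip}).
Finally, (\ref{eqdist}) follows from the chain rule and (\ref{eqpull}) by summing a geometric series.
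\end{proof}

We call $t$ a \emph{cutting time} of $x\in X_\infty\cap\inte(Q)$ if $\delta(x_t)<\rho_t(x)$.

\begin{proposition}\label{propcuts}
For every integer $L\geq1$ there is a constant $C_L$ such that the following holds for every $N$. If $\ell(Q)$ is sufficiently small in terms
of $L$ and $N$, then every $x\in X_\infty\cap\inte(Q)$ has at most $N/L+C_L$ cutting times in $[0,N)$.
\end{proposition}

\begin{proof}
Let $W$ be the set of points $b$ such that $T^jb$ is defined and lies in $S$ for some $1\leq j\leq L$. This set is definable and disjoint from $S$.
It has dimension at most $1$, because $T^j$ is injective on each of the finitely many sets $Z_w$ with $w$ of length $j$.
Let $\eta$, $\Gamma_i$ and $p_i$ $(1\leq i\leq I)$ be given by Lemma \ref{lemgap}. They depend on $L$ but not on $N$.

Call a cutting time $t$ \emph{close} if there is another cutting time $t+j<N$ with $1\leq j\leq L$. At most $N/L+1$ cutting times in $[0,N)$ are not close.

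Let $t$ be close, with $j$ as above. A point of $S$ nearest to $x_{t+j}$ lies in $\Delta(x_{t+j},\rho_{t+j}(x))$. By Lemma \ref{lempull} it has
the form $y_{t+j}$. Then $b=y_t$ lies in $W$, and (\ref{eqpull}) and (\ref{eqrho}) give
\[
|b-x_t|\leq\lambda^{-j}\rho_{t+j}(x)\leq(\mu/\lambda)^j\delta(x_t)\leq\kappa\,\delta(x_t).
\]
Put $c=(1-\kappa)/2$. It follows that
\begin{equation}\label{eqb1}
2c\,\delta(x_t)\leq\delta(b)\leq2\delta(x_t).
\end{equation}
Since $\delta(x_t)\leq\mu^N\ell$, the point $b$ lies in some $\Gamma_i$ when $\ell$ is small. We call this $i$ the label of $t$.
As $p_i\in S$, we have $\delta(x_t)\leq|x_t-p_i|$, and hence
\begin{equation}\label{eqb2}
2c\,|x_t-p_i|\leq|b-p_i|\leq2|x_t-p_i|.
\end{equation}
By Lemma \ref{lemgap} (2), the distance $|x_t-p_i|$ tends to $0$ with $\ell$, uniformly in $Q$, $x$ and $t$.

Now let $t<t'$ be close cutting times with the same label $i$, and let $b,b'\in\Gamma_i$ be the corresponding points. Put $p=p_i$ and $n=t'-t$,
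and let $w$ be the word of length $n$ with $x_t\in Z_w$. Both $x_t$ and $x_{t'}=f_w(x_t)$ are arbitrarily close to $p$, and there are only
finitely many pairs $(w,p)$ with $w$ of length at most $N$. So for small $\ell$ we must have $p\in\cl(Z_w)$ and $f_w(p)=p$.
Moreover, (\ref{eqexp}) then applies at each of the $n$ steps, and gives
\[
|x_{t'}-p|\geq\lambda^n|x_t-p|.
\]
By (\ref{eqb2}) we get $|b'-p|\geq c\lambda^n|b-p|$. If $c\lambda^n\geq1$, then Lemma \ref{lemgap} (3) and (\ref{eqb1}) yield
\[
\delta(x_{t'})\geq\tfrac12\delta(b')\geq\tfrac14c\lambda^n\delta(b)\geq\tfrac12c^2\lambda^n\delta(x_t).
\]
On the other hand, $\delta(x_{t'})<\rho_{t'}(x)\leq\mu^n\delta(x_t)$. Since $\lambda=\mu^2$, this forces $\mu^n<2/c^2$.
The same bound holds trivially if $c\lambda^n<1$. Thus $n\leq n_0$, where $n_0$ depends only on $\lambda$.

So each label occurs at most $n_0+1$ times, and we can take $C_L=1+I(n_0+1)$.
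\end{proof}

\section{A growth inequality}\label{secgrowth}

Let $\Prob$ be normalized Lebesgue measure on $Q$, and let $\E$ be the corresponding expectation. We measure the loss at time $t$ by
\[
u_t(x)=\max\big\{0,\log(\rho_t(x)/\delta(x_t))\big\}.
\]
Thus $u_t$ vanishes unless $t$ is a cutting time, and
\begin{equation}\label{eqsum}
\log\rho_N=\log\rho_0+N\log\mu-\sum_{t=0}^{N-1}u_t .
\end{equation}

For a word $w$ of length $t\leq N$ let $Y_w=T^t(Z_w\cap\inte(Q))$. On $Y_w$ we define two functions by
\[
\rho(T^tx)=\rho_t(x),\qquad h(T^tx)=\ell^{-2}|\det DT^t(x)|^{-1}\qquad(x\in Z_w\cap\inte(Q)).
\]
Then $h$ is the density of the image of $\Prob|_{Z_w}$ under $T^t$. Lemma \ref{lempull} says that for $y\in Y_w$ the disc $\Delta(y,\rho(y))$
lies in $Y_w$, and that for $y'$ in this disc
\begin{equation}\label{eqY}
|\rho(y')-\rho(y)|\leq|y'-y|,\qquad|\log h(y')-\log h(y)|\leq C_0|y'-y|.
\end{equation}

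\begin{lemma}\label{lemtail}
There is a constant $C_1$, depending only on $T$, such that if $\ell(Q)$ is sufficiently small in terms of $N$, then
\[
\Prob(u_t>K)\leq C_1e^{-K}\qquad\text{for all } 0\leq t<N\text{ and } K\geq0 .
\]
\end{lemma}

\begin{proof}
Fix a word $w$ of length $t$. By the Vitali covering lemma there are points $y_i\in Y_w$ such that, with $r_i=\rho(y_i)$, the discs
$\Delta(y_i,r_i/10)$ are disjoint and the discs $\Delta(y_i,r_i/2)$ cover $Y_w$. On $\Delta(y_i,r_i/2)$ we have $\rho\leq2r_i$ by (\ref{eqY}).
For small $\ell$ the function $h$ also lies between $h(y_i)/2$ and $2h(y_i)$ there.

If $u_t(x)>K$ and $x_t\in\Delta(y_i,r_i/2)$, then $\delta(x_t)<2e^{-K}r_i$. By Lemma \ref{lemtube} the integral of $h$ over the set of these points $x_t$
is $O(e^{-K}r_i^2h(y_i))$. This is at most a constant times $e^{-K}\int_{\Delta(y_i,r_i/10)}h\,dm$.
Summing over $i$ gives $\Prob(Z_w\cap\{u_t>K\})\leq C_1e^{-K}\Prob(Z_w)$, and it remains to sum over $w$.
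\end{proof}

\begin{proposition}\label{propgrowth}
There are $N\geq1$, $s\in(0,1/2]$, $\theta\in(0,1)$ and $\ell_0>0$ such that for every dyadic square $Q$ with $\ell(Q)\leq\ell_0$
\[
\E\big[(\rho_N/20)^{-s}\big]\leq\theta\,\ell(Q)^{-s}.
\]
\end{proposition}

\begin{proof}
Choose $K\geq1$ with $C_1e^{-K}\leq\frac14\log\mu$, then $L$ with $K/L\leq\frac14\log\mu$, and then $N$ with
\[
\log20+5+KC_L\leq\tfrac12N\log\mu .
\]
Choose $\ell_0$ so that Proposition \ref{propcuts} and Lemma \ref{lemtail} apply. By (\ref{eqsum}), the variable $\xi=\log(20\ell/\rho_N)$ satisfies
\[
\xi=\log20+\log(\ell/\rho_0)+\sum_{t=0}^{N-1}u_t-N\log\mu .
\]
We have $\Prob(\log(\ell/\rho_0)>v)\leq4e^{-v}$ for $v\geq0$, so $\E\log(\ell/\rho_0)\leq4$. Next, $u_t\leq K+\max\{u_t-K,0\}$ at a cutting time,
and $u_t=0$ at all other times. Proposition \ref{propcuts} and Lemma \ref{lemtail} therefore give
\[
\E\sum_{t=0}^{N-1}u_t\leq K(N/L+C_L)+NC_1e^{-K}\leq KC_L+\tfrac12N\log\mu .
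\]
Hence $\E\xi\leq-1$.

Up to a constant, $\xi$ is a sum of $N+1$ nonnegative variables, each with tail $O(e^{-v})$. So $\Prob(|\xi|>v)=O(e^{-v/(N+1)})$, uniformly in $Q$.
With $s_0=1/(2N+2)$ it follows that $\E[\xi^2e^{s_0|\xi|}]\leq M$ for some $M$ independent of $Q$. Put $s=\min\{s_0,1/(2M)\}$.
From $e^{s\xi}\leq1+s\xi+s^2\xi^2e^{s|\xi|}$ we obtain
\[
\E e^{s\xi}\leq1-s+s^2M\leq1-s/2 .
\]
This is the claim, with $\theta=1-s/2$.
\end{proof}

\section{Proof of Theorem \ref{thmplane}}\label{secproofplane}

We fix $N$, $s$, $\theta$ and $\ell_0$ as in Proposition \ref{propgrowth}. We are free to decrease $\ell_0$, and we take it to be a power of $1/2$.
For a dyadic square $Q\subseteq X$ let $a_Q=\mathbf{1}_Q/m(Q)$. For nonnegative $\varphi\in L^1(m)$ put
\[
[\varphi]=\inf\Big\{\sum_Qc_Q\,\ell(Q)^{-s}\ :\ \varphi=\sum_Qc_Qa_Q\text{ a.e.},\ c_Q\geq0\Big\}\in[0,\infty].
\]
This quantity is countably subadditive, and $\sum_Qc_Q=\int\varphi\,dm$ in every such representation.

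\begin{lemma}\label{lematom}
Let $h\geq0$ be a Lipschitz function with constant $A$ on a dyadic square $R$ of side $\ell'$. Then
\[
[h\mathbf{1}_R]\leq(\ell')^{-s}\Big(\int_Rh\,dm+7A(\ell')^3\Big).
\]
\end{lemma}

\begin{proof}
On each dyadic subsquare of side $2^{-k}\ell'$ let $h_k$ be the infimum of $h$ over that subsquare. Then $h=h_0+\sum_{k\geq1}(h_k-h_{k-1})$ almost everywhere.
The $k$-th term is constant on squares of side $2^{-k}\ell'$, and it lies between $0$ and $\sqrt2A\,2^{1-k}\ell'$.
Since $s\leq1/2$, we have $\sum_{k\geq1}\sqrt2\,2^{1-k}2^{ks}\leq7$, and the claim follows.
\end{proof}

\begin{lemma}\label{lemLY}
If $\ell_0$ is small enough, then $[\LL^Na_Q]\leq\theta\,\ell(Q)^{-s}$ whenever $\ell(Q)\leq\ell_0$. Moreover, for every $\varphi\geq0$
\begin{equation}\label{eqLY}
[\LL^N\varphi]\leq\theta[\varphi]+\ell_0^{-s}\int\varphi\,dm .
\end{equation}
\end{lemma}

\begin{proof}
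The function $\LL^Na_Q$ is the sum, over the words $w$ of length $N$, of the functions $h\mathbf{1}_{Y_w}$ of Section \ref{secgrowth}. Fix $w$.
For $y\in Y_w$ choose a dyadic square $R\ni y$ with $\rho(y)/8<\ell(R)\leq\rho(y)/4$. By (\ref{eqY}) we have $R\subseteq Y_w$, and
\[
2\ell(R)<\rho<10\,\ell(R)\quad\text{on }R .
\]
The maximal squares among those chosen cover $Y_w$ and have disjoint interiors. On each of them $\rho$ exceeds the diameter, so $\log h$ is
$C_0$-Lipschitz on $R$ by (\ref{eqY}). For small $\ell_0$, the function $h$ is then Lipschitz on $R$ with constant $2C_0\inf_Rh$. Lemma \ref{lematom} gives
\[
[h\mathbf{1}_R]\leq\big(1+14C_0\ell(R)\big)\ell(R)^{-s}\int_Rh\,dm\leq\int_R(\rho/20)^{-s}h\,dm ,
\]
provided $\ell_0$ is so small that $1+14C_0\mu^N\ell_0\leq2^s$. Summing over $R$ and $w$ we get $[\LL^Na_Q]\leq\E[(\rho_N/20)^{-s}]$.
The first claim now follows from Proposition \ref{propgrowth}.

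If $\ell(Q)>\ell_0$, then $a_Q$ is an average of functions $a_{Q'}$ with $\ell(Q')=\ell_0$, so that $[\LL^Na_Q]\leq\ell_0^{-s}$.
Applying the two bounds to a representation of $\varphi$ gives (\ref{eqLY}).
\end{proof}

We shall use the following spectral decomposition theorem.

\begin{theorem}[Lasota, Li and Yorke \cite{LLY}]\label{thmLLY}
Let $P$ be a linear operator on $L^1(m)$ that maps densities to densities. Suppose there is a compact set $\mathcal{F}\subseteq L^1(m)$ with
$\dist(P^n\varphi,\mathcal{F})\to0$ for every density $\varphi$. Then there are densities $g_1,\ldots,g_H$ with disjoint supports, permuted by $P$,
and bounded linear functionals $c_1,\ldots,c_H$, such that $\|P^n(\varphi-\sum_ic_i(\varphi)g_i)\|_{L^1}\to0$ for every $\varphi\in L^1(m)$.
\end{theorem}

Let $M_0=1+\ell_0^{-s}/(1-\theta)$, and let $\KK$ be the set of densities $\varphi$ with $[\varphi]\leq M_0$. In a nearly optimal representation of $\varphi\in\KK$,
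the squares of side less than $\ell$ contribute at most $2M_0\ell^s$ to the $L^1$ norm. The other squares contribute an element of a bounded subset
of a finite-dimensional space. So $\KK$ is relatively compact in $L^1(m)$.

By (\ref{eqLY}), every density $\varphi$ with $[\varphi]<\infty$ satisfies $\LL^{Nn}\varphi\in\KK$ for large $n$. These $\varphi$ are dense among all densities,
and $\LL$ does not increase the $L^1$ norm. Hence Theorem \ref{thmLLY} applies to $\LL$, with $\mathcal{F}=\bigcup_{0\leq i<N}\LL^i(\cl(\KK))$.
This proves part (2) of Theorem \ref{thmplane}, except for the rate.

The average of the $g_i$ over a cycle of the permutation is an invariant density. Let $\nu_1,\ldots,\nu_{H'}$ be the acips obtained in this way.
They are mutually singular. Taking Ces\`aro means in part (2), we see that every acip is a convex combination of them. In particular, the normalized
restriction of $\nu_j$ to an invariant set of positive $\nu_j$-measure equals $\nu_j$, so $\nu_j$ is ergodic.
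Let $G$ be the set of points of $X_\infty$ that lie in none of their basins. By Birkhoff's theorem every $g_i$ vanishes almost everywhere on $G$.
Since $T^{-1}G=G$, we get $m(G)=\int_G\LL^n1\,dm\to0$. This proves part (1).

It remains to establish the rate. Let $\BB$ be the space of functions $\sum_Qc_Qa_Q$ with complex coefficients and $\sum_Q|c_Q|\ell(Q)^{-s}<\infty$,
normed by the infimum of these sums. It is a Banach space, continuously embedded in $L^1(m)$, and by Lemma \ref{lematom} it contains the Lipschitz functions.
Iterating (\ref{eqLY}) gives $[\LL^{Nn}a_Q]\leq(1+M_0)\ell(Q)^{-s}$, so the powers of $\LL^N$ are uniformly bounded on $\BB$.

Only finitely many dyadic squares have side greater than $\ell_0$. Hence, by the first claim of Lemma \ref{lemLY}, for any $\theta'>\theta$ the image of the
unit ball of $\BB$ under $\LL^N$ is covered by finitely many balls of radius $\theta'$. By Nussbaum's formula \cite{Nussbaum}, the essential spectral radius
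of $\LL^N$ on $\BB$ is at most $\theta$. Consequently every $\varphi\in\BB$ can be written as $\varphi_1+\varphi_2$, where $\varphi_1$ is a finite sum of eigenfunctions
of $\LL^N$ with eigenvalues of modulus $1$, and $\LL^{Nn}\varphi_2$ tends to $0$ exponentially fast.

The function $\psi=\varphi_1-\sum_ic_i(\varphi)g_i$ is also a finite sum of such eigenfunctions in $L^1(m)$, and $\LL^{Nn}\psi\to0$. So $\psi=0$, which means that
$\varphi-\sum_ic_i(\varphi)g_i=\varphi_2$. This completes the proof of Theorem \ref{thmplane}.

\section{A semialgebraic map in dimension three}\label{secexample}

Fix $r\geq2$, and let $q=\max\{4,r+1\}$. The construction is built on the function
\[
\sigma(y,z)=\frac{z^{25q}}{(y^2+z^2)^{12q}},\qquad\sigma(0,0)=0 .
\]
It is analytic away from the origin and homogeneous of degree $q>r$, so it is of class $C^r$ on $\R^2$. Direct computation shows that, with $J=2^{23q+1}$,
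\begin{equation}\label{eqsigma}
|\nabla\sigma(y,z)|=O(|z|^{q-1}),\qquad 2\sigma(y,z)\leq J\sigma(4y,2z)\quad\text{for }z>0 .
\end{equation}
Here and below the implied constants depend only on $q$. The essential feature of $\sigma$ is its behavior under $(y,z)\mapsto(4y,2z)$.
Along the orbit from $(\varepsilon^2,\varepsilon^2)$ to $(1,\varepsilon)$ both coordinates grow, while $\sigma$ drops from about $\varepsilon^{2q}$ to about $\varepsilon^{25q}$.

Inside $(0,1)^3$ we choose two cubes of equal size with disjoint closures, and call them chamber I and chamber II. We identify each with $(-2,2)^3$ by a homothety,
and use coordinates $(x,y,z)$ in both. As the two homotheties have the same ratio, derivatives can be computed in these coordinates.
Let $0<\eta<1/4$ be small in terms of $q$. We define four kinds of pieces and branches.

\begin{enumerate}
\item The piece $U_1$ lies in chamber I and is given by $0<x<3/4$, $|y|<\eta$, $|z|<\eta$. It is mapped into chamber I by
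\[
f_1(x,y,z)=(2x,\ 2y,\ 2z).
\]
\item The piece $U_2$ lies in chamber I and is given by $|x-1|<\eta$, $|y|<\eta$, $|z|<\eta$. It is mapped into chamber II by
\[
f_2(x,y,z)=\big(2(x-1),\ 2y/x^5,\ 2z/x^5\big).
\]
\item For each integer $j$ with $-J\leq j<J$, the piece $U_{3,j}$ lies in chamber II and is given by
\[
0<y<1/2,\quad0<z<\eta,\quad|x|<\sigma(y,z),\quad j<\frac{2x}{\sigma(4y,2z)}<j+1 .
\]
It is mapped into chamber II by
\[
f_{3,j}(x,y,z)=\big(2x-j\sigma(4y,2z),\ 4y,\ 2z\big).
\]
\item The piece $U_4$ lies in chamber II and is given by $0<z<\eta$, $|x|<z^6$, $|y-1|<z^6$. It is mapped into chamber I by
\[
f_4(x,y,z)=\big(2z,\ 2x+4z^5,\ 2(y-1)+4z^5\big).
\]
\end{enumerate}

We call these the \emph{main pieces}, discarding any that are empty, and we write $U_3=\bigcup_jU_{3,j}$. They are disjoint open semialgebraic sets.
Each branch is triangular up to a permutation of the coordinates, and is a $C^r$ diffeomorphism near the closure of its piece.
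By (\ref{eqsigma}), its derivative differs by $O(\eta)$ from $2\,\mathrm{Id}$, from $\operatorname{diag}(2,4,2)$, or from twice a permutation matrix.
So for small $\eta$ condition (3) of Definition \ref{defpe} holds with $\lambda=3/2$, and the images lie in the stated chambers.
The branches $f_{3,j}$ are analytic off the line $y=z=0$, which meets $\cl(U_3)$ only at the center of chamber II. The other branches are analytic.

By (\ref{eqsigma}) again, a point of chamber II with $0<y<1/2$, $0<z<\eta$ and $|x|<\sigma(y,z)$ lies either in $U_3$ or on the boundary of some $U_{3,j}$.
The image $(x',y',z')$ of a point of $U_3$ satisfies
\begin{equation}\label{eqfold}
0<x'<\sigma(y',z').
\end{equation}

For an integer $k\geq1$ let $G_k$ be the nonempty open subset of chamber I given by
\[
|2^kx-1|<2^{-5qk},\qquad|y-x^5/8|<2^{-(20q+18)k},\qquad|z-x^5/8|<2^{-(10q+6)k}.
\]
Let $k_0$ be large in terms of $q$ and $\eta$. We remove the closures of the main pieces from $(0,1)^3$, and intersect what is left with the open cubes of a fine grid.
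The resulting sets are called \emph{reset pieces}. If the grid is fine enough, each of them can be mapped into $G_{k_0}$ by a homothety of ratio $2$.
This completes the definition of a piecewise $C^r$ expanding map $T$ of $[0,1]^3$ with semialgebraic pieces and rational branches.

The next lemma describes one cycle through the main pieces. During a cycle the uncertainty in the first coordinate is compressed by means of (\ref{eqfold}),
and the uncertainty in the other two grows by a much smaller power. The branch $f_4$ then rotates the roles of the three coordinates.
The division by $x^5$ in $f_2$ prevents the uncertainty in the first coordinate from spreading to the others.

\begin{lemma}\label{lemcycle}
Suppose $k_0$ is sufficiently large, and let $k\geq k_0$. Every point of $G_k\cap X_\infty$ is mapped into $G_{2k}$ by $T^{3k+3}$, and it passes
only through main pieces on the way.
\end{lemma}

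\begin{proof}
Write the point as
\[
x=2^{-k}(1+e_0),\qquad y=\tfrac18x^5(1+e_1),\qquad z=\tfrac18x^5(1+e_2).
\]
Since $x^5/8\geq2^{-5k-4}$, the definition of $G_k$ gives
\begin{equation}\label{eqerr}
|e_0|<2^{-5qk},\qquad|e_1|<2^{4-(20q+13)k},\qquad|e_2|<2^{4-(10q+1)k}.
\end{equation}
For $0\leq i<k$ the point $2^i(x,y,z)$ lies in $U_1$, and $2^k(x,y,z)$ lies in $U_2$. Applying $f_2$ we reach the point of chamber II with coordinates
\[
x'=2e_0,\qquad y'=2^{-4k-2}(1+e_1),\qquad z'=2^{-4k-2}(1+e_2).
\]
By homogeneity, $\sigma(y',z')=2^{-(4k+2)q}\sigma(1+e_1,1+e_2)$. For large $k$ this exceeds $2^{1-5qk}$, and hence $|x'|$.

The orbit avoids the boundaries of the pieces, and by (\ref{eqfold}) the inequality $|x|<\sigma(y,z)$ persists under the branches $f_{3,j}$.
For $0\leq i\leq2k$ we have $4^iy'<1/2$ and $2^iz'<\eta$. So the next $2k+1$ steps are all taken in $U_3$. They lead to a point $(x'',y'',z'')$ with
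\[
y''=1+e_1,\qquad z''=2^{-2k-1}(1+e_2),\qquad0<x''<\frac{(z'')^{25q}}{(y'')^{24q}}<2^{-50qk}.
\]
As $(z'')^6\geq2^{-12k-12}$, this point lies in $U_4$. Its image $(\tilde x,\tilde y,\tilde z)$ under $f_4$ satisfies
\[
2^{2k}\tilde x-1=e_2,\qquad\tilde y-\tilde x^5/8=2x'',\qquad\tilde z-\tilde x^5/8=2e_1 .
\]
Using (\ref{eqerr}), $q\geq4$ and $k\geq5$, we find
\[
|e_2|<2^{-10qk},\qquad|2x''|<2^{-(40q+36)k},\qquad|2e_1|<2^{-(20q+12)k}.
\]
These are the inequalities that define $G_{2k}$. The number of steps is $k+1+(2k+1)+1$.
\end{proof}

\section{Proof of Theorem \ref{thmspace}}\label{secproofspace}

First let $d=3$, let $T$ be the map of Section \ref{secexample}, and take any point of $X_\infty$. If its orbit meets a reset piece, then it enters $G_{k_0}$,
and by Lemma \ref{lemcycle} it never meets a reset piece again. So after discarding finitely many iterates we may assume that the orbit stays in the main pieces.

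It cannot remain in $U_1$ forever, because the positive coordinate $x$ doubles there. It cannot remain in $U_3$ forever, because the positive coordinate $y$
is multiplied by $4$ there. Hence the orbit runs through $U_4$, $U_1$, $U_2$, $U_3$ in this cyclic order, infinitely often.
Let $z_n\in(0,\eta)$ be its third coordinate at the $n$-th visit to $U_4$. Let $k_n$ and $k_n'$ be the numbers of steps that it then spends in $U_1$ and in $U_3$.

After the $n$-th visit to $U_4$ the first coordinate is $2z_n$, and the other two are $4z_n^5(1+O(\eta))$. The orbit reaches $U_2$ when $2^{k_n}\cdot2z_n=1+O(\eta)$.
After $f_2$ is applied, the last two coordinates are $4z_n^4(1+O(\eta))$. The orbit returns to $U_4$ when $4^{k_n'}\cdot4z_n^4=1+O(\eta)$, and then
\[
z_{n+1}=2^{k_n'}\cdot4z_n^4(1+O(\eta))=2z_n^2(1+O(\eta)).
\]
For small $\eta$ this gives $z_n^2\leq z_{n+1}\leq3z_n^2$, so that $z_n\to0$. With $L_n=\log_2(1/z_n)$ we therefore have $L_n\to\infty$ and
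\[
L_{n+1}=2L_n+O(1),\qquad k_n=L_n+O(1),\qquad k_n'=2L_n+O(1).
\]
In particular $L_1+\cdots+L_{n-1}=(1+o(1))L_n$.

When the orbit leaves chamber I after the $n$-th visit to $U_4$, it has spent $(2+o(1))L_n$ steps in each of the two chambers. When it next leaves chamber II,
it has spent $(2+o(1))L_n$ steps in chamber I and $(4+o(1))L_n$ steps in chamber II. Take a continuous function on $X$ that equals $1$ on chamber I and $0$ on chamber II.
Its time averages tend to $1/2$ along the first sequence of times, and to $1/3$ along the second. So the empirical measures do not converge.

For $d>3$ we take the product of $T$ with $d-3$ copies of the doubling map of $[0,1]$. This is again a piecewise $C^r$ expanding map with semialgebraic pieces and
rational branches. Its empirical measures project to those of $T$, so they diverge at almost every point.

Thus every basin has measure zero, and there is no physical measure. Finally, if $\nu$ were an acip, then by Birkhoff's theorem the empirical measures would converge
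$\nu$-almost everywhere, and hence on a set of positive Lebesgue measure. This is impossible, and Theorem \ref{thmspace} is proved.

\end{document}
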